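\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Kuz}{N,\psi\backslash G/N,\psi}
\newcommand{\RR}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Transfer between the Kuznetsov and stable trace formulas]{The transfer operator between the Kuznetsov formula and the stable trace formula is an isomorphism for all real quasi-split groups}
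\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sakellaridis showed that a Fourier transform carries test measures for the Kuznetsov formula of $\SL_2$ to stable test measures for its trace formula. We extend this comparison to all quasi-split groups over local fields of characteristic zero. The transfer operator is an explicit oscillatory integral, and it satisfies matching, character identities and the fundamental lemma for the Hecke algebra. Our main result is that it is an isomorphism between Harish-Chandra Schwartz spaces. This is unconditional for all real and complex quasi-split groups, and for $\GL_r$; for other $p$-adic groups it depends on expected properties of tempered $L$-packets. For $\GL_r$ we also compute the inverse operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Functoriality}

A quasi-split group and its Whittaker model have the same $L$-group. The relative form of ``beyond endoscopy'' therefore calls for a comparison between the Kuznetsov formula and the stable trace formula. For $\SL_2$, the local comparison is the main theorem of Sakellaridis \cite[Theorem 4.2.1]{Sa1}, completed in \cite{Sa2}; it is the local counterpart of Rudnick's thesis \cite{Ru}. It provides an explicit operator which (1) matches test functions, (2) pulls stable characters back to Bessel distributions, (3) becomes an isomorphism once the Kuznetsov side is enlarged, and (4) satisfies the fundamental lemma. We treat these four statements in arbitrary rank.

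\subsection{Overview}

Let $G$ be a connected quasi-split reductive group over a local field $F$ of characteristic zero. Complex groups are viewed as real groups, so $F$ is $p$-adic or $\RR$. Fix a Borel subgroup $B=AN$ with modular character $\delta$, and a representative $w$ of the longest Weyl element. Fix a generic character $\psi=\psi_F\circ\lambda$ of $N$, where $\lambda:N\to\mathbb G_a$ is an $F$-homomorphism. Haar measures are related by $dg=\delta(a)\,dn_1\,da\,dn_2$ for $g=n_1wan_2$.

Let $\cS(G)\subset\cC(G)$ be the Schwartz and Harish-Chandra Schwartz spaces of functions. The Kloosterman integrals
$$O_f(a)=\int_{N\times N}f(n_1wan_2)\,\psi^{-1}(n_1n_2)\,dn_1\,dn_2$$
of their elements form spaces $\cS(\Kuz)\subset\cC(\Kuz)$ of functions on $A$.

Let $\chi:G\to\fc$ be the invariant-theoretic quotient by conjugation. Let $\fc'\subset\fc(F)$ be the strongly regular locus, with a smooth positive measure $dc$. Dividing $dg$ by $dc$ gives measures $\omega_c$ on the stable classes $X_c=\chi^{-1}(c)$, $c\in\fc'$. The stable orbital integrals $\chi_!f(c)=\int_{X_c}f\omega_c$ form spaces $\cS(\frac GG)\subset\cC(\frac GG)$. Multiplication by $\delta(a)da$, resp.\ $dc$, converts our functions to the measures used in \cite{Sa1}.

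Dividing $\delta(a)\,da\,dn$ by $dc$ likewise gives measures $\omega_c$ on
$$Y_c=\{(a,n)\in A\times N:\chi(wan)=c\},$$
which has dimension $\dim N$. Let $F^\times$ act on $A\times F$ by
\begin{equation}\label{action}
s\cdot(a,x)=\bigl(a\,(2\check\rho)(s)^{-1},\,sx\bigr).
\end{equation}
Call a sequence $\eta_j\in C_c^\infty(A\times F)$ \emph{admissible} if it is uniformly bounded, is eventually $1$ on each compact set, and satisfies the following condition. For $F=\RR$, its first derivatives along \eqref{action} are uniformly bounded; for $p$-adic $F$, it is invariant under a fixed open subgroup of $F^\times$. The transfer operator is
\begin{equation}\label{T}
\cT O(c)=\lim_{j\to\infty}\int_{Y_c}\eta_j(a,\lambda(n))\,O(a)\,\psi(n)\,\omega_c .
\end{equation}
Below, $\Theta_\pi$ is the character of $\pi$ and $J_\pi$ its Bessel distribution (\S\ref{ssrel}).

\begin{theorem}\label{main}
\begin{enumerate}
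\item For $O\in\cC(\Kuz)$ and $c\in\fc'$, the integrals in \eqref{T} converge absolutely, and their limit exists and is the same for all admissible sequences. The operator $\cT$ maps $\cC(\Kuz)$ to $\cC(\frac GG)$, and $\cS(\Kuz)$ to $\cS(\frac GG)$.
\item If a finite combination $\Theta=\sum m_\pi\Theta_\pi$ of irreducible characters is stable, then $\Theta(\cT O_f)=\sum m_\pi J_\pi(f)$ for $f\in\cS(G)$, and only generic $\pi$ contribute. If all $\pi$ are tempered, this holds for $f\in\cC(G)$.
\item Suppose that $F$ is Archimedean, or that $G=\GL_r$, or more generally that hypothesis \textup{(P)} of \S\ref{ssP} holds. Then
$$\cT:\cC(\Kuz)\longrightarrow\cC(\tfrac GG)$$
is an isomorphism. Thus $\cS^-_{L(\Ad,1)}:=\cT^{-1}\cS(\frac GG)$ is an enlargement of $\cS(\Kuz)$ which $\cT$ maps isomorphically onto $\cS(\frac GG)$.
\item Let $F$ be $p$-adic with residue field $\mathbb F_q$, let $G$ and $\psi$ be unramified with respect to a hyperspecial subgroup $K$, and give $N\cap K$ volume $1$. Let $b\in\cC(G)$ be the $K$-biinvariant function with spherical transform $L(\pi,\Ad,1)$. For all $K$-biinvariant $h\in\cS(G)$,
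$$\cT O_{h*b}=\zeta_G\cdot\chi_!h,\qquad \zeta_G=q^{\dim G}/|G(\mathbb F_q)|.$$
\end{enumerate}
\end{theorem}

Hypothesis (P) says that stable tempered packets exist, detect stable orbital integrals, and have one generic member each. Statements (1), (2) and (4) do not use it.

For $\GL_r$, Theorem \ref{inverse} shows that the inverse operator is a regularization of
\begin{equation}\label{Tinv}
\cT^{-1}\Phi(a)=\int_N\Phi(\chi(wan))\,|\det\kappa(wan)|^{-1}\,\psi^{-1}(n)\,dn,
\end{equation}
where $\kappa(x)$ is the matrix with rows $e_rx^{r-1},\dots,e_rx,e_r$, and $e_r=(0,\dots,0,1)$.

\subsection{Example: $\SL_2$}

Take $wa=\left(\begin{smallmatrix}&-\zeta^{-1}\\ \zeta\end{smallmatrix}\right)$ and $n=\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$. Then $\tr(wan)=\zeta x$, and \eqref{T} regularizes $\int|\zeta|O(\zeta)\psi(c/\zeta)\,d^\times\zeta$. This is the Fourier convolution $\mathcal F_{\mathrm{Id},1}$ of \cite{Sa1}, applied to the measure $|\zeta|^2O(\zeta)d^\times\zeta$. The constant $\zeta_G=(1-q^{-2})^{-1}$ is also the one found there.

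\subsection{Earlier work and method}

The comparisons of this kind that we know in the literature are of rank one: \cite{Sa1,Sa2}, their extension to spherical varieties \cite{Sa3}, and the approach of Gan and Wan through the theta correspondence \cite{GW}. Unpublished computations in higher rank by Sakellaridis and Chen Wan are mentioned in \cite{Sa1}, as is a characterization of the enlarged spaces by Beuzart-Plessis; we have seen neither. Ben-Zvi and Gunningham \cite{BZG} constructed a categorical analog.

The idea behind \eqref{T}, to integrate along $N$ against $\psi$ and then push forward to $\fc$, is taken from the proof of the character identity in \cite[\S4.2]{Sa1}. Over $p$-adic fields such integrals stabilize, as Lapid and Mao \cite{LM} showed for matrix coefficients, following Casselman and Shalika. The regularization through $\ker\lambda$ in \S\ref{sstemp} is that of Sakellaridis and Venkatesh \cite[\S6.3]{SV}. The local Kuznetsov formula that we use is due to Beuzart-Plessis \cite[\S2]{BP2}, who also proved a $p$-adic Paley--Wiener theorem for Bessel distributions. The mirabolic unfolding behind \eqref{Tinv} is a local form of that of Jacquet and Zagier \cite{JZ}.

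Two further ingredients are needed, mainly at Archimedean places. The first is a non-stationary phase estimate on $N$, based on an observation in the spirit of Kostant \cite{Ko}; it is strong enough to produce a Schwartz transfer (Section \ref{sectools}). The second is a lower bound for normalized Whittaker functionals, polynomial over the whole tempered spectrum, which gives surjectivity (Section \ref{seciso}).

\subsection{Open problems}

We do not prove statement (3) for all $p$-adic groups. By (2), surjectivity of $\cT$ would imply that every non-zero stable combination of tempered characters involves a generic representation, which is a form of Shahidi's generic packet conjecture. We also do not describe $\cS^-_{L(\Ad,1)}$ by asymptotics at infinity, as \cite{Sa1} does for $\SL_2$, and we have a geometric inverse only for $\GL_r$. A general inverse should be related to the Lafforgue transform, for which explicit formulas are known for $\SL_2$ and $\GL_2$ and conjectural in general \cite{Luo}. Positive characteristic and global comparisons are not treated.

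\subsection{Notation}

Varieties are identified with their $F$-points, $B^-=AN^-$ is opposite to $B$, and $K$ is a special maximal compact subgroup in good position. We write $R_gf(x)=f(xg)$, and $\sigma(g)=1+\log\|g\|$ for an algebraic norm $\|\cdot\|\geq1$. We use the following properties of Harish-Chandra's function $\Xi$; see \cite[Chapters 1--2]{BP1}. For large $d$ and $c\in\fc'$,
\begin{equation}\label{HC}
\int_N\Xi\sigma^{-d}<\infty,\quad\int_{X_c}\Xi\sigma^{-d}\omega_c<\infty,\quad\int_K\Xi(xky)\,dk=\Xi(x)\Xi(y).
\end{equation}
Smooth matrix coefficients of tempered representations are $O(\Xi)$. We also use the density theorem \cite[Theorem 4.1]{Ar}: the regular orbital integrals of $f\in\cC(G)$ vanish if $\Theta_\pi(f)=0$ for all tempered $\pi$.

For a unitary representation of a real group, $S_m(v)$ is the Sobolev norm of order $m$. A representation is \emph{generic} if its smooth vectors carry a non-zero continuous $(N,\psi^{-1})$-equivariant functional. For irreducible representations this functional is unique up to a scalar.

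\section{Basic tools: regularized Whittaker integrals}\label{sectools}

\subsection{Transversality}

For $s\in F^\times$, let $\iota_s$ be conjugation by $\check\rho(s)\in G_{\mathrm{ad}}(F)$. Then $\lambda\circ\iota_s=s\lambda$. Fix $t\in F$ with $|t|\ge2$, taking $t=2$ for $F=\RR$, and put $\iota=\iota_t$. The powers $\iota^k$, $k\ge0$, expand $N$ and are bounded on $\mathfrak b^-$.

Since $N$ is open in $B^-\backslash G$, each $Y\in\mathfrak b^-$ defines a vector field $\xi_Y$ on $N$. Its local flow $n\mapsto n_s$ is given by
\begin{equation}\label{flow}
n\exp(sY)=b_sn_s,\qquad b_s\in B^-,\ n_s\in N.
\end{equation}

\begin{lemma}\label{transv}
For every $n\neq1$ in $N$ there is $Y\in\mathfrak b^-$ with $\xi_Y\lambda(n)\ne0$.
\end{lemma}

\begin{proof}
Using an invariant form on $\mathfrak g$, write $d\lambda=\langle e,\cdot\rangle$ with $e\in\mathfrak n^-$ of height $-1$. By genericity, $e$ is regular nilpotent. Differentiating \eqref{flow} and using $e\perp\mathfrak b^-$ gives $\xi_Y\lambda(n)=\langle e,\Ad(n)Y\rangle$. If this vanishes for all $Y$, then $\Ad(n)^{-1}e\in\mathfrak n^-$. As $\Ad(n)^{-1}e-e\in\mathfrak b$, the element $n$ centralizes $e$. It therefore normalizes the unique Borel subalgebra $\mathfrak b^-$ containing $e$, so $n\in B^-\cap N=\{1\}$.
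\end{proof}

Hence each $n\ne1$ has arbitrarily small neighborhoods with analytic coordinates $(\lambda,y)$, ranging over a product, in which the lines $y=\mathrm{const}$ are short flow lines of some $\xi_Y$. We call them \emph{boxes}. By \eqref{flow}, two points on such a line differ by left and right multiplication by small elements of $B^-$.

\subsection{The regularized integral}

Let $E$ be a smooth function from $G$ to a Banach space. For $F=\RR$, let $\nu_{m,d}(E)$ be the supremum of $\|g\|^{-d}|E'(g)|$, where $g\in G$ and $E'$ runs over the derivatives of $E$ of order $\le m$ along fixed bases of left- and right-invariant vector fields. Call $E$ \emph{moderate} if, for some $d$, all $\nu_{m,d}(E)$ are finite. For $p$-adic $F$, call $E$ moderate if it is biinvariant under a compact open subgroup $K_0$.

\begin{proposition}\label{phase}
Let $E$ be moderate, let $\theta'\in C_c^\infty(N\smallsetminus\{1\})$, and put
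$$I_k=\int_NE(n)\,\theta'(\iota^{-k}n)\,\psi^{\pm1}(n)\,dn\qquad(k\ge0).$$
If $F$ is $p$-adic, then $I_k=0$ for $k\ge k_0(K_0,\theta')$. If $F=\RR$, for each $d$ there is $m$ such that $|I_k|\ll2^{-k}\nu_{m,d}(E)$, uniformly in $E$, in $k$, and in $\theta'$ in a bounded set.
\end{proposition}

\begin{proof}
Put $E_k=E\circ\iota^k$, and let $|t|^h$ be the Jacobian of $\iota$ on $N$. Then
$$I_k=|t|^{hk}\int_NE_k(n)\,\theta'(n)\,\psi_F(\pm t^k\lambda(n))\,dn.$$
By a partition of unity we may assume that $\theta'$ is supported in a box.

In the $p$-adic case, all $E_k$ are biinvariant under one open subgroup of $B^-$. Taking the boxes small, we may assume that $E_k$, $\theta'$ and the density of $dn$ do not depend on the coordinate $\lambda$. The integral over $\lambda$ then vanishes for large $k$.

In the real case, integrate by parts $m$ times along $(\xi_Y\lambda)^{-1}\xi_Y$, gaining $2^{-km}$. By \eqref{flow}, $\xi_Y^jE_k$ is a combination, with polynomial coefficients, of two-sided derivatives of $E_k$ along $\mathfrak b^-$. Since $\iota^k$ is bounded on $\mathfrak b^-$, these derivatives are $\ll\nu_{m,d}(E)\|\iota^kn\|^d$ for $j\le m$. On the box, $\|\iota^kn\|\ll2^{Ck}$ with $C$ depending only on $G$. Take $m\ge h+Cd+1$.
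\end{proof}

Choose a real $\theta\in C_c^\infty(N)$, equal to $1$ near the identity, with $\theta(n^{-1})=\theta(n)$. Put $\theta_k=\theta\circ\iota^{-k}$. Applying the proposition to $\theta'=\theta-\theta\circ\iota$ shows that, for moderate $E$, the limit
$$\int_N^\reg E\,\psi^{\pm1}:=\lim_{k\to\infty}\int_N\theta_kE\,\psi^{\pm1}$$
exists. It equals the ordinary integral when $E|_N$ is integrable. The proposition also shows that it is independent of $\theta$, and that it is unchanged when the whole integrand is translated by an element of $N$. Indeed, either operation alters $\theta_k$ by $\theta_k'\circ\iota^{-k}$, where for large $k$ the $\theta'_k$ are bounded in $C_c^\infty(N\smallsetminus\{1\})$; in the $p$-adic case they are eventually constant.

\begin{corollary}\label{flat}
Let $\mathcal F$ be $\cS(G)$ or $\cC(G)$. For each $f\in\mathcal F$ there is $f^\flat\in\mathcal F$ such that
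$$D(f^\flat)=\int_N^\reg D(R_nf)\,\psi^{-1}(n)\,dn$$
for every continuous conjugation-invariant functional $D$ on $\mathcal F$.
\end{corollary}

\begin{proof}
Let $\overline{\mathcal F}$ be the Hausdorff space of coinvariants under conjugation, and let $E_f(g)\in\overline{\mathcal F}$ be the class of $R_gf$. Then $E_f(g_1gg_2)=E_{f'}(g)$, where $f'(x)=f(g_1xg_2)$. In the $p$-adic case $E_f$ is therefore biinvariant under a compact open subgroup, and we take $f^\flat=\int\theta_k(n)\psi^{-1}(n)R_nf\,dn$ with $k$ large.

In the real case, two-sided derivatives of $E_f$ are again of the form $E_{f'}$. The action of $G$ on $\mathcal F$ has moderate growth, so $E_f$ is moderate with respect to each continuous seminorm of $\overline{\mathcal F}$. By Proposition \ref{phase}, $\int\theta_kE_f\psi^{-1}$ converges in the Fr\'echet space $\overline{\mathcal F}$, continuously in $f$. Let $f^\flat$ be any lift of the limit.
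\end{proof}

\subsection{Tempered functions}\label{sstemp}

\begin{lemma}\label{conv}
Let $f\in\cC(G)$ and $c\in\fc'$.
\begin{enumerate}
\item[(a)] $\int_N\Xi(n)\sigma(n)^d(1+|\lambda(n)|)^{-1}dn<\infty$ for every $d$.
\item[(b)] $\int_{X_c}|f(gu)|\,\omega_c(g)\ll\Xi(u)\sigma(u)^d$ for some $d$ and all $u\in G$.
\item[(c)] $\iint|f(n_1wan_2)|\,dn_1dn_2$ is a locally bounded function of $a\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The group $N$ is covered by a compact set and the sets $\iota^k(\Omega)$, $k\ge1$, where $\Omega$ runs over finitely many boxes. On $\iota^k(\Omega)$ we have $\sigma\ll k$, so $\int_{\iota^k(\Omega)}\Xi\ll k^{d_0}$ by \eqref{HC}. Along each line $y=\mathrm{const}$ of $\Omega$, the function $\Xi\circ\iota^k$ varies by a bounded factor, since $\iota^k$ is bounded on $\mathfrak b^-$. The average of $(1+|t^k\lambda|)^{-1}$ over such a line is $O(k|t|^{-k})$. So $\iota^k(\Omega)$ contributes $O(k^{d+d_0+1}|t|^{-k})$, which is summable.

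(b) Average over conjugation of $g$ by $K$. Then use $|f(k^{-1}gku)|\ll\Xi(gku)\sigma(g)^{-d}\sigma(u)^d$ and \eqref{HC}.

(c) Let $C$ be a compact neighborhood of $wa$ in $BwB$. For $g\in C$, the integrals $\iint(\Xi\sigma^{-2d})(n_1gn_2)\,dn_1dn_2$ are mutually comparable, by changes of variables in $n_1,n_2$. Also $\sigma(n_1gn_2)\gg\sigma(n_1)+\sigma(n_2)$, because $n_1,n_2$ are regular functions on the affine variety $BwB$. Finally, $\int_C\Xi(n_1gn_2)\,dg\ll\Xi(n_1)\Xi(n_2)$ by the last formula of \eqref{HC}. Average over $g\in C$ and apply the first formula of \eqref{HC}.
\end{proof}

For $F=\RR$, let $\cD$ denote differentiation at $s=1$ along $\iota_s$, or along \eqref{action}.

\begin{lemma}\label{limit}
Let $E_j$ be integrable functions on $N$, with $|E_j|\le C\,\Xi\sigma^d$ and $E_j\to E$ pointwise. If $F$ is $p$-adic, assume that they are invariant under $\iota_s$ for $s$ in a fixed open subgroup of $F^\times$. If $F=\RR$, assume that the $\cD E_j$ are integrable, obey the same bound, and tend pointwise to $\cD E$. Then $\lim_j\int_NE_j\psi^{\pm1}$ exists and depends only on $E$.
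\end{lemma}

\begin{proof}
In the $p$-adic case, averaging over $s$ shows that we may restrict all the integrals to a fixed set $|\lambda|\le C'$. In the real case, write $\psi^{\pm1}=e^{iy\lambda}=(1+iy\lambda)^{-1}(1+\cD)e^{iy\lambda}$, with $y\in\RR^\times$. As $\cD$ has constant divergence, integration by parts gives
$$\int_NE_j\psi^{\pm1}=\int_N\bigl(q_0(\lambda)E_j+q_1(\lambda)\cD E_j\bigr)\psi^{\pm1},$$
with fixed functions $q_i(\lambda)=O((1+|\lambda|)^{-1})$. In both cases we conclude by Lemma \ref{conv}(a) and dominated convergence.
\end{proof}

\section{Transfer between the Kuznetsov formula and the stable trace formula}

\subsection{Relative characters}\label{ssrel}

For an admissible representation $\pi$ of finite length, put
$$J_\pi(f)=\int_N^\reg\tr\bigl(\pi(f)\pi(n)\bigr)\psi(n)\,dn.$$
Here $f\in\cS(G)$, or $f\in\cC(G)$ if $\pi$ is tempered. Since $\pi(R_nf)=\pi(f)\pi(n)^{-1}$, Corollary \ref{flat} gives
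\begin{equation}\label{char}
J_\pi(f)=\Theta_\pi(f^\flat).
\end{equation}
The regularized integral of matrix coefficients is a continuous form on $\pi\times\tilde\pi$, equivariant under $N$ in each variable, and $J_\pi(f)$ is its value on $\pi(f)\in\pi\hat\otimes\tilde\pi$. So $J_\pi=0$ unless $\pi$ is generic.

For tempered $\pi$, write
$$\cB_\pi(v,v')=\int_N^\reg\langle\pi(n)v,v'\rangle\psi(n)\,dn.$$
Lemma \ref{limit} allows other cutoffs in place of $\theta_k$. Cutoffs in $\lambda$ alone show that this is the normalization of \cite{SV,Sa1}. Dilates of a positive definite function with value $1$ at the identity show that $\cB_\pi\ge0$. For irreducible $\pi$, uniqueness of Whittaker functionals then gives $\cB_\pi(v,v')=\ell(v)\overline{\ell(v')}$ for a functional $\ell$.

For $F=\RR$, Proposition \ref{phase} with $d=0$ shows that there is $m_0$, independent of $\pi$, with
\begin{equation}\label{upper}
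|\cB_\pi(v,v')|\ll S_{m_0}(v)S_{m_0}(v').
\end{equation}
The same bound holds uniformly for the truncated integrals. Let $\mu$ be the Plancherel measure of $G$. The following is a case of \cite[Theorem 2.3.2]{BP2}; we prove it in our normalization.

\begin{proposition}\label{LKF}
For $f\in\cC(G)$ we have
$$\int_A|O_f(a)|^2\delta(a)\,da\le\int|J_\pi(f)|^2\,d\mu(\pi).$$
\end{proposition}

\begin{proof}
Let $f'\in C_c^\infty(BwB)$ and $P_k=\int\theta_k(n)\psi(n)\pi(n)\,dn$. By Lemma \ref{conv}(c) and the Plancherel formula,
\begin{align*}
\int_AO_f\overline{O_{f'}}\,\delta\,da&=\iint\psi^{-1}(n_1n_2)\int_Gf(n_1gn_2)\overline{f'(g)}\,dg\,dn_1dn_2\\
&=\lim_k\int\tr\bigl(P_k\pi(f)P_k\pi(f')^*\bigr)\,d\mu(\pi).
\end{align*}
For $p$-adic $F$ the integrand is independent of $k$ for large $k$, uniformly in $\pi$. For $F=\RR$, let $\Delta$ be the Laplacian $1-\sum X_i^2$ of a basis of $\mathfrak g$. The operators $\Delta^{-m_0}P_k\Delta^{-m_0}$ converge in norm and are uniformly bounded. So the integrand is dominated by the product of the Hilbert--Schmidt norms of $\pi(\Delta^{m_0}f\Delta^{m_0})$ and $\pi(\Delta^{m_0}f'\Delta^{m_0})$, which is integrable.

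Since $\cB_\pi=\ell\otimes\bar\ell$, we obtain
$$\int_AO_f\overline{O_{f'}}\,\delta\,da=\int J_\pi(f)\overline{J_\pi(f')}\,d\mu(\pi).$$
Taking $f=f'$ gives equality of the two norms for $f'$. As $O_{f'}$ ranges over all of $C_c^\infty(A)$, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Matching and character identities}

\begin{proof}[Proof of Theorem \ref{main}(1) and (2)]
We show that
\begin{equation}\label{key}
\cT O_f=\chi_!f^\flat .
\end{equation}
This implies (1) by Corollary \ref{flat}, and (2) by \eqref{char}.

Fix $c\in\fc'$. The big cell has full measure in $X_c$, because it meets this geometrically irreducible variety. Indeed, over $\bar F$ the class of a regular $\gamma\in A$ contains $\gamma N^-$, and $N^-$ meets $BwB$.

For $g=n_1wan_2$ put $\lambda(g)=\lambda(n_1n_2)$, and for $\eta\in C_c^\infty(A\times F)$ put $\eta(g)=\eta(a,\lambda(g))$. The map $(m,a,n)\mapsto m^{-1}wanm$ identifies $N\times Y_c$ with $X_c\cap BwB$, compatibly with measures. Moreover,
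$$O_f(a)\psi(n)=\iint f(m^{-1}wanmu)\,\psi^{-1}(u)\,dm\,du.$$
Hence, subject to absolute convergence,
\begin{equation}\label{unfold}
\begin{gathered}
\int_{Y_c}\eta\,O_f\,\psi\,\omega_c=\int_NE_{\eta,f}(u)\psi^{-1}(u)\,du,\\
\text{where}\quad E_{\eta,f}(u)=\int_{X_c}\eta(g)f(gu)\,\omega_c(g).
\end{gathered}
\end{equation}

By Lemma \ref{conv}(c), absolute convergence follows once $\int_{Y_c}|\eta|\omega_c<\infty$. To see this, choose $f_0\ge0$ in $C_c^\infty(BwB)$ with $\iint f_0(n_1wan_2)\ge1$ whenever $a$ lies in the projection of the support of $\eta$. The same unfolding, without characters, gives
$$\int_{Y_c}|\eta|\omega_c\le\int_N\int_{X_c}|\eta(g)|f_0(gu)\,\omega_c(g)\,du.$$
Here $\lambda(u)=\lambda(gu)-\lambda(g)$ is bounded on the support of the integrand, so the right side is finite by Lemma \ref{conv}(a),(b). In particular, $E_{\eta,f}$ is integrable.

The automorphism $\iota_s$ preserves $X_c$ and $\omega_c$, and acts on $(a,\lambda(g))$ by \eqref{action}. Therefore
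$$E_{\eta,f}\circ\iota_s=E_{\eta\circ s,\,f\circ\iota_s}.$$
For $F=\RR$ this gives $\cD E_{\eta,f}=E_{\cD\eta,f}+E_{\eta,\cD f}$, with $\cD f\in\cC(G)$. For $p$-adic $F$, we have $f\circ\iota_s=f$ for $s$ near $1$.

Now let $\eta_j$ be admissible. By Lemma \ref{conv}(b) and dominated convergence, the sequence $E_{\eta_j,f}$ satisfies the hypotheses of Lemma \ref{limit}, with limit $E(u)=\chi_!(R_uf)(c)$. So does the sequence $\theta_jE$. Thus \eqref{unfold} tends to $\int^\reg_NE\psi^{-1}$, which equals $\chi_!f^\flat(c)$ by Corollary \ref{flat}.
\end{proof}

\subsection{The fundamental lemma}

\begin{proof}[Proof of Theorem \ref{main}(4)]
The function $L(\pi,\Ad,1)$ is smooth on the tempered spherical spectrum, so $b$ exists by the Paley--Wiener theorem recalled in \S\ref{ssP}. Let $\pi$ be irreducible and tempered, with a unit $K$-fixed vector $v$. By Lapid and Mao's consequence of the Casselman--Shalika formula \cite[\S2]{LM},
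$$\cB_\pi(v,v)=\zeta_G/L(\pi,\Ad,1).$$
Hence \eqref{char} gives $\Theta_\pi((h*b)^\flat)=J_\pi(h*b)=\zeta_G\Theta_\pi(h)$. If $\pi$ has no $K$-fixed vector, both sides vanish. The density theorem and \eqref{key} give the claim.
\end{proof}

\section{The transfer operator is an isomorphism}\label{seciso}

\subsection{Packets and the Paley--Wiener theorem}\label{ssP}

Let $MU$ be a standard parabolic subgroup, and $\tau$ a unitary discrete series representation of $M$. Let $\pi_\tau$ be its unitary induction from the opposite parabolic $MU^-$. Two such representations are either isomorphic or disjoint, and Plancherel-almost every tempered representation is an irreducible $\pi_\tau$. For unitary unramified twists $\tau_\nu$, we realize all $\pi_{\tau_\nu}$ on one space of functions on $K$.

We use two known facts; see \cite[\S2]{LM} and, for $F=\RR$, \cite[Chapter 15]{Wa}. First, $\pi_\tau$ is generic if and only if $\tau$ is generic for $\psi|_{N\cap M}$. Second, in that case the absolutely convergent integral $\cB_\tau$ is non-zero.

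\medskip\noindent\textbf{Hypothesis (P).} \emph{The discrete series of each standard Levi subgroup is partitioned into finite packets $\Pi$, with combinations $\Theta_\Pi=\sum_{\tau\in\Pi}c_\tau\Theta_{\pi_\tau}$. The partition and the coefficients are compatible with unramified twists, and:}
\begin{enumerate}
\item[(a)] \emph{each $\Pi$ has exactly one generic member $\tau$; its coefficient is $1$, and $\Theta_\Pi$ depends only on the isomorphism class of $\pi_\tau$;}
\item[(b)] \emph{each $\Theta_\Pi$ is stable, and $\chi_!\varphi=0$ whenever $\varphi\in\cC(G)$ is annihilated by all $\Theta_\Pi$.}
\end{enumerate}

\medskip
For $F=\RR$ this is a theorem, and we always use the Langlands packets, with all $c_\tau=1$. Their size is bounded, and their members share an infinitesimal character. Part (a) is due to Kostant and Vogan (see \cite[\S3]{AK}), and (b) to Shelstad \cite[Lemmas 5.2, 5.3]{Sh}. For $p$-adic $\GL_r$, take singletons: discrete series are generic, stable conjugacy is conjugacy, and (b) is the density theorem.

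For $F=\RR$, put $|\tau|=2+\|\Lambda_\tau\|^2$, where $\Lambda_\tau$ is the infinitesimal character. A quantity is \emph{polynomially bounded} if it is at most $|\tau|^d$ in absolute value, with $d$ independent of $\tau$. Let $\Delta_K\ge1$ be $1$ plus the positive Laplacian of $K$. Because the Casimir element of $G$ acts on $\pi_\tau$ by a scalar of size $O(|\tau|)$,
\begin{equation}\label{sob}
S_m(v)\le|\tau|^{d_m}\|\Delta_K^mv\|\qquad(v\in\pi_\tau^\infty).
\end{equation}

The Paley--Wiener theorem of Harish-Chandra, Arthur and Waldspurger \cite[Theorem 2.6.1]{BP1} says the following. A family of operators $Q_\tau$ on the $\pi_\tau$ has the form $\pi_\tau(f)$, with $f\in\cC(G)$, if and only if:
\begin{itemize}
\item it commutes with all intertwining operators between the $\pi_\tau$;
\item $Q_{\tau_\nu}$ is smooth in $\nu$;
\item for $p$-adic $F$, it is biinvariant under a compact open subgroup; for $F=\RR$, each $\nu$-derivative, multiplied on both sides by any power of $\Delta_K$, has norm $O(|\tau|^{-d})$ for every $d$.
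\end{itemize}
In the $p$-adic case such a family is supported on finitely many orbits of unramified twists, each of which is compact.

\subsection{A lower bound for Whittaker functionals}

\begin{proposition}\label{lower}
For generic $\tau$ there is $v\in\pi_\tau^\infty$ with $\cB_{\pi_\tau}(v,v)=1$. If $F=\RR$ and $m$ is given, $v$ can be chosen with $S_m(v)$ polynomially bounded.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to $M$.} Put $N_M=N\cap M$, and compute inner products in $\pi_\tau$ by integration over $U$. Fix $\beta\in C_c^\infty(U)$ with $\int\beta\psi=1$. For $v_1\in\tau^\infty$, let $v$ be the vector supported on the open cell with $v(u)=\beta(u)v_1$ for $u\in U$. For $n\in N_M$ and $u'\in U$,
$$\langle\pi_\tau(nu')v,v\rangle=\langle\tau(n)v_1,v_1\rangle\int_U\beta(n^{-1}unu')\overline{\beta(u)}\,du.$$
This is integrable over $N$, and integration against $\psi$ gives $\cB_{\pi_\tau}(v,v)=\cB_\tau(v_1,v_1)$. The first assertion follows, since $\cB_\tau\ne0$.

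From now on $F=\RR$. We have $S_m(v)\ll S_m(v_1)$, since $\mathfrak g$ acts on such vectors through $\tau(\mathfrak m)$ and first-order differential operators on $U$. Write $\cB_\tau=\ell\otimes\bar\ell$. It suffices to find $v_1$ with $\ell(v_1)=1$ and $S_m(v_1)$ polynomially bounded.

\emph{Step 2: the total mass.} Let $Z$ be the identity component of the real points of the split center of $M$, and let $d_\tau$ be the formal degree. Unfolding and Schur orthogonality give, for $v,v'\in\tau^\infty$,
$$\int_{ZN_M\backslash M}|\cB_\tau(\tau(g)v,v')|^2\,dg=d_\tau^{-1}\|v\|^2\,\cB_\tau(v',v').$$
All integrals converge absolutely, because matrix coefficients of $\tau$ are Harish-Chandra Schwartz modulo $Z$. Hence $g\mapsto\ell(\tau(g)v)$ has squared norm $d_\tau^{-1}\|v\|^2$.

Let $\alpha$ run over the simple relative roots of $M$, and let $H_\alpha\in\mathfrak m_{\mathrm{der}}$ be the dual basis. Put $a=\exp(\sum x_\alpha H_\alpha)$, and let $\rho$ be the half-sum of the positive roots of $M$. For $u\in U(\mathfrak m)$ and $k\in K\cap M$, define
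$$W^u(x,k)=a^{-\rho}\,\ell(\tau(a)\tau(u)\tau(k)v),\qquad W=W^1.$$
Norms below are in $L^2(dx\,dk)$. By the Iwasawa decomposition, and because $\Ad(k^{-1})u$ stays bounded,
\begin{equation}\label{mass}
\|W\|=d_\tau^{-1/2}\|v\|,\qquad\|W^u\|\ll_ud_\tau^{-1/2}S_{\deg u}(v).
\end{equation}
If $H'_\alpha=H_\alpha-\rho(H_\alpha)$ and $X\in\mathfrak n_M$ has relative root $\gamma$, then
\begin{equation}\label{rules}
\partial_{x_\alpha}W^u=W^{H'_\alpha u},\qquad W^{Xu}=-d\psi(X)\,a^\gamma\,W^u.
\end{equation}
Here $d\psi(X)=0$ unless $\gamma$ is simple.

\emph{Step 3: the mass does not escape.} We claim that there are $\varepsilon>0$ and $m_1$, depending only on $M$, such that for all $\alpha$
\begin{equation}\label{moments}
\|e^{x_\alpha}W\|+\|e^{-\varepsilon x_\alpha}W\|\ll d_\tau^{-1/2}S_{m_1}(v).
\end{equation}
The first term is bounded by \eqref{mass} and \eqref{rules}, taking $X$ of root $\alpha$ with $d\psi(X)\ne0$.

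For the second we use the device of Casselman and Osborne \cite{CO}. With $s$ running over the absolute Weyl group of $M$, put
$$p(T)=\prod_s\bigl(T-\langle s\Lambda_\tau,H_\alpha\rangle\bigr).$$
Its coefficients are the eigenvalues on $\tau$ of elements $z_i$ of the center of $U(\mathfrak m)$, which do not depend on $\tau$. Let $\mathfrak u_\alpha$ be the sum of the positive eigenspaces of $\operatorname{ad}H_\alpha$. The Harish-Chandra homomorphism to the centralizer of $H_\alpha$ shows that $\sum z_i(H'_\alpha)^i\in\mathfrak u_\alpha U(\mathfrak m)$. The only simple root in $\mathfrak u_\alpha$ is $\alpha$. So \eqref{rules} gives $u_1,u_2\in U(\mathfrak m)$, independent of $\tau$, with
$$p(\partial_{x_\alpha})W=W^{u_1}=e^{x_\alpha}W^{u_2}.$$
Use the first expression where $x_\alpha\ge0$ and the second where $x_\alpha\le0$. For $0<\varepsilon\le1$ this yields
\begin{equation}\label{pW}
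\|e^{-\varepsilon x_\alpha}p(\partial_{x_\alpha})W\|\ll d_\tau^{-1/2}S_{m_1}(v).
\end{equation}

The infinitesimal character of a discrete series is integral on coroots. We can therefore fix $\varepsilon$, independently of $\tau$, so that all roots of $p$ lie in $2\varepsilon\mathbb Z$. Suppose now that $y\in2\varepsilon\mathbb Z$, that $V\in L^2(\RR)$, and that $V_1=(\partial_x-y)V$ satisfies $e^{-\varepsilon x}V_1\in L^2$. Then
$$V(x)=\begin{cases}\displaystyle\int_{-\infty}^xe^{y(x-x')}V_1(x')\,dx'&(y\le0),\\[2mm] \displaystyle-\int_x^{\infty}e^{y(x-x')}V_1(x')\,dx'&(y\ge2\varepsilon).\end{cases}$$
Indeed, a multiple of $e^{yx}$ is excluded in the first case because $V$ is $L^2$ near $-\infty$, and in the second because $e^{-\varepsilon x}V$ is $L^2$ near $+\infty$. Young's inequality gives
$$\|e^{-\varepsilon x}V\|\le\varepsilon^{-1}\|e^{-\varepsilon x}V_1\|.$$
Apply this in the variable $x_\alpha$ to remove the linear factors of $p$ from \eqref{pW} one at a time. The intermediate functions are in $L^2$ by \eqref{mass}. This proves \eqref{moments}.

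\emph{Step 4: conclusion.} Take for $v$ a unit vector in a lowest $K\cap M$-type. Each Sobolev norm of $v$ is polynomially bounded, and so is $d_\tau$, by the formulas for the lowest $K$-type and the formal degree. By \eqref{mass}, \eqref{moments} and Chebyshev's inequality, at least half of $\|W\|^2=d_\tau^{-1}$ comes from a region $\max_\alpha|x_\alpha|\le C\log|\tau|$. So there is $g=ak$ for which both $\|g\|$ and $|\ell(\tau(g)v)|^{-1}$ are polynomially bounded. Take $v_1=\tau(g)v/\ell(\tau(g)v)$.
\end{proof}

\subsection{Proof of the isomorphism}

\begin{proof}[Proof of Theorem \ref{main}(3)]
By statement (2) and (P), if $\tau$ is the generic member of $\Pi$ then
\begin{equation}\label{packet}
\Theta_\Pi(\cT O_f)=J_{\pi_\tau}(f)\qquad(f\in\cC(G)).
\end{equation}
If $\cT O_f=0$, then $J_{\pi_\tau}(f)=0$ for generic $\tau$ by \eqref{packet}, and for other $\tau$ automatically. So $O_f=0$ by Proposition \ref{LKF}. This proves injectivity.

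For surjectivity, let $\varphi\in\cC(G)$. For generic $\tau\in\Pi$, put $\phi(\tau)=\Theta_\Pi(\varphi)$. This is smooth under unramified twists and depends only on $\pi_\tau$. For $F=\RR$ it decays rapidly in $|\tau|$ with all its derivatives; for $p$-adic $F$ it is supported on finitely many orbits. By \eqref{packet} and (P)(b), it suffices to find $f\in\cC(G)$ with
\begin{equation}\label{goal}
J_{\pi_\tau}(f)=\phi(\tau)\qquad\text{for all generic }\tau.
\end{equation}
We will choose finite-rank operators $E_\tau\geq0$ on $\pi_\tau$, coming from the action of $K$, and put
$$j(\tau)=\int_N^\reg\tr\bigl(E_\tau\pi_\tau(n)\bigr)\psi(n)\,dn=\sum_i\cB_{\pi_\tau}(E_\tau v_i,v_i),$$
for an orthonormal basis $(v_i)$ adapted to the $K$-types.

For $p$-adic $F$, let $E_\tau$ be the projector to the vectors fixed by an open normal subgroup $K_1$ of $K$. Then $j$ is smooth, being an integral over a fixed compact set, and it increases as $K_1$ shrinks. By Proposition \ref{lower} and compactness, one $K_1$ makes $j>0$ on all orbits that meet the support of $\phi$.

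For $F=\RR$, fix $\beta\in C_c^\infty(\RR)$ with $0\le\beta\le1$ and $\beta=1$ on $[0,1]$, and put
$$E_\tau=\beta(|\tau|^{-d}\Delta_K),$$
with $d$ to be chosen. Take $v$ from Proposition \ref{lower}, with $m=2m_0+2$. Write $v=v'+v''$, where $v'$ is the projection to the $K$-types with $\Delta_K\le|\tau|^d$. By \eqref{upper} and \eqref{sob},
$$\cB_{\pi_\tau}(v'',v'')^{1/2}\ll|\tau|^{d_{m_0}-d}\,\|\Delta_K^{m_0+1}v\|.$$
Fix $d$ so large that the left side is at most $\frac12$ for all $\tau$. By positivity of $\cB_{\pi_\tau}$,
$$j(\tau)\ge\cB_{\pi_\tau}(v',v')/\|v'\|^2\ge1/(4\|v\|^2).$$
So $1/j$ is polynomially bounded.

Each $\nu$-derivative of $j$ is polynomially bounded too. Indeed, the rank of $E_\tau$ is polynomially bounded. So are the norms of $\pi_\tau(u)E_\tau\pi_\tau(u')$ for fixed $u,u'\in U(\mathfrak g)$, by \eqref{sob}. The same holds for their $\nu$-derivatives, as $\pi_{\tau_\nu}(u)$ and $|\tau_\nu|$ are polynomial in $\nu$. An $l$-th $\nu$-derivative of $\pi_{\tau_\nu}(g)$ has norm $O(\sigma(g)^l)$. Hence every $\nu$-derivative of the function $g\mapsto\tr(E_\tau\pi_\tau(g))$ has polynomially bounded seminorms $\nu_{m,1}$, and Proposition \ref{phase} applies.

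In both cases, put $Q_\tau=\phi(\tau)j(\tau)^{-1}E_\tau$, with $Q_\tau=0$ if $\tau$ is not generic or $\phi(\tau)=0$. The numbers $\phi(\tau)$, $j(\tau)$ and $|\tau|$ depend only on the isomorphism class of $\pi_\tau$, and $E_\tau$ comes from $K$. So this family commutes with intertwining operators. The estimates above verify the other conditions of the Paley--Wiener theorem. The resulting $f\in\cC(G)$ satisfies \eqref{goal}.
\end{proof}

For $F=\RR$, both spaces are Fr\'echet quotients of $\cC(G)$, and $\cT$ is continuous by the proof of Corollary \ref{flat}. It is therefore a topological isomorphism.

\section{The inverse transfer for $\GL_r$}

Let $G=\GL_r$ over any local field of characteristic zero, with $N$ upper triangular. Let $P$ be the stabilizer of $e_r$, and put $\varphi^p(x)=\varphi(p^{-1}xp)$. The theory of the Kirillov model \cite[\S4]{LM} provides a right Haar measure $dp$ on $P$ such that, for all irreducible tempered $\pi$ and smooth $v$,
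\begin{equation}\label{Kir}
\int_{N\backslash P}\cB_\pi(\pi(p)v,\pi(p)v)\,dp=\|v\|^2.
\end{equation}

Let $s(c)$ be the companion matrix of $c\in\fc$. If $\kappa(x)$ is invertible, then $\kappa(x)\in P$ and $x=\kappa(x)^{-1}s(\chi(x))\kappa(x)$. So $(\kappa,\chi)$ identifies the open set $\det\kappa\ne0$ with $P\times\fc$. We normalize $dc$ by $dg=dp\,dc$. Then $\chi_!\varphi(c)=\int_P\varphi^p(s(c))\,dp$.

\begin{theorem}\label{inverse}
Let $\varphi\in\cC(G)$ and $\Phi=\chi_!\varphi$. Let $\eta_j\in C_c(N\backslash P)$ satisfy $0\le\eta_j\le1$ and $\eta_j\to1$ pointwise. Put $\Phi_j(x)=\int_P\eta_j(p)\varphi^p(x)\,dp$. Then, in $L^2(A,\delta(a)da)$,
$$\cT^{-1}\Phi(a)=\lim_j\int_N\Phi_j(wan)\,\psi^{-1}(n)\,dn.$$
For regular semisimple $x$ with $\det\kappa(x)\ne0$, we have
$$\Phi_j(x)\to|\det\kappa(x)|^{-1}\Phi(\chi(x)).$$
If $\Phi\in C_c^\infty(\fc)$, one can choose $\varphi$ so that $\Phi_j(x)$ is this limit multiplied by $\tilde\eta_j(\kappa(x))$, where the cutoffs $\tilde\eta_j\in C_c(P/N)$ tend to $1$ and do not depend on $\Phi$.
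\end{theorem}

\begin{proof}
By the Dixmier--Malliavin theorem (trivially, in the $p$-adic case), we may assume that $\varphi=\varphi_1*\varphi_2$ with $\varphi_i\in\cC(G)$. For $\varphi'\in\cC(G)$, the function $J_\pi((\varphi'*\varphi'^*)^p)$ is the sum of the non-negative terms
$$\cB_\pi\bigl(\pi(p)\pi(\varphi')v_i,\ \pi(p)\pi(\varphi')v_i\bigr)$$
over an orthonormal basis. By \eqref{Kir}, its integral over $N\backslash P$ is $\|\pi(\varphi')\|_{\mathrm{HS}}^2$. Polarization and the Cauchy--Schwarz inequality give
\begin{gather*}
\int_{N\backslash P}J_\pi(\varphi^p)\,dp=\Theta_\pi(\varphi),\\
\int_{N\backslash P}|J_\pi(\varphi^p)|\,dp\le\|\pi(\varphi_1)\|_{\mathrm{HS}}\|\pi(\varphi_2)\|_{\mathrm{HS}}.
\end{gather*}
The last bound is bounded and $\mu$-integrable as a function of $\pi$, hence lies in $L^2(\mu)$.

Choose $\dot\eta_j\in C_c(P)$ whose integral over $N$ is $\eta_j$, and put $f_j=\int_P\dot\eta_j(p)\varphi^p\,dp\in\cC(G)$. By dominated convergence, $J_\pi(f_j)\to\Theta_\pi(\varphi)$ in $L^2(\mu)$. By Theorem \ref{main}, $\cT^{-1}\Phi=O_f$ for some $f$ with $J_\pi(f)=\Theta_\pi(\varphi)$. So $O_{f_j}\to\cT^{-1}\Phi$ in $L^2$, by Proposition \ref{LKF}. Unfolding, which is justified by Lemma \ref{conv}(c), gives
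$$O_{f_j}(a)=\int_{N\backslash P}\eta_j(p)O_{\varphi^p}(a)\,dp=\int_N\Phi_j(wan)\psi^{-1}(n)\,dn.$$

Left translation by $\kappa\in P$ multiplies $dp$ by $|\det\kappa|$. Hence, with $\kappa=\kappa(x)$ and $c=\chi(x)$,
$$\Phi_j(x)=|\det\kappa|^{-1}\int_P\eta_j(\kappa^{-1}p)\,\varphi^p(s(c))\,dp,$$
which has the stated limit. Finally, if $\Phi\in C_c^\infty(\fc)$, fix $\beta\in C_c^\infty(P)$ of integral $1$, and take $\varphi(x)=\beta(\kappa(x))\Phi(\chi(x))$. The last assertion then holds with $\tilde\eta_j(\kappa)=\int_P\eta_j(\kappa^{-1}p)\beta(p)\,dp$.
\end{proof}

\end{document}
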